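\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\CLP}{\mathrm{CLP}}
\newcommand{\FB}{\textnormal{\texttt{FindBundle}}}
\newcommand{\OB}{\textnormal{\texttt{Outbid}}}

\title{An Auction Algorithm for the Restricted Santa Claus Problem\\ with Submodular Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Santa Claus problem, indivisible goods are divided among $n$ agents so as to maximize the smallest value that an agent receives. We study the restricted assignment case with monotone submodular valuations, for which the best known approximation factor was doubly logarithmic. We give a deterministic $14$-approximation algorithm that uses only value queries. It is an ascending auction that solves no linear program and handles a given target value in at most $5n^2$ steps. It extends to XOS valuations given demand and XOS queries, and it answers a question of Bamas, Garg, and Rohwedder on matchings in non-uniform hypergraphs.

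A modified auction handles assignment costs. It yields a $(14+\epsilon)$-approximation that never exceeds a given budget. For this variant, only a logarithmic factor was known, even for additive valuations.
\end{abstract}

\tableofcontents

\section{Introduction}

Max-min fairness is one of the basic objectives in the allocation of indivisible goods. A set $G$ of $m$ goods is to be divided among a set $A$ of $n$ agents, each with a valuation $v_i:2^G\to\R_+$. The aim is to find disjoint bundles $X_1,\dots,X_n$ that maximize $\min_i v_i(X_i)$. Bez\'akov\'a and Dani~\cite{BD} showed that it is NP-hard to approximate the optimum within a factor below $2$, even for additive valuations. Since the work of Bansal and Sviridenko~\cite{BS}, the problem has been known as the \emph{Santa Claus problem}.

Much of the literature concerns the \emph{restricted assignment} case. Here every good $j$ has an intrinsic value $p_j$, and each agent values it at either $p_j$ or $0$. For additive valuations, Bansal and Sviridenko obtained an $O(\log\log n/\log\log\log n)$-approximation by rounding the configuration LP. Feige~\cite{Feige} proved that this LP has a constant integrality gap, and Haeupler, Saha, and Srinivasan~\cite{HSS} made his proof algorithmic. A second approach, due to Asadpour, Feige, and Saberi~\cite{AFS}, builds on Haxell's hypergraph matching theorem~\cite{Haxell}. It led to polynomial-time algorithms with factor $13$~\cite{AKS} and then $4+\epsilon$~\cite{CM,DRZ}, and to the bound $3.534$ on the integrality gap~\cite{HS}.

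\medskip
Less is known when the goods have diminishing returns. Bamas, Garg, and Rohwedder~\cite{BGR} introduced the restricted case with submodular valuations. In their model $v_i(X)=f(X\cap\Gamma_i)$, where $f$ is monotone submodular and $\Gamma_i$ is the set of goods that agent $i$ accepts. They gave a randomized $O(\log\log(n+m))$-approximation and left open whether a constant factor is possible. To the best of our knowledge, their bound has not been improved.

The difficulty is that the contribution of a good now depends on the bundle containing it. One agent may be satisfied with ten goods while another needs a million, so an overlap that is negligible for the second can ruin the first. The arguments for the additive case rely on all agents measuring an overlap in the same way.

\medskip
Prices provide a common scale for such conflicts. In an \emph{auction algorithm}, prices only rise, and an agent obtains a good by outbidding its current holder~\cite{Bertsekas,DGS,KC,GK}. Garg, Husi\'c, and V\'egh~\cite{GHV} showed how to run such an auction for non-separable preferences over divisible goods. Each of their agents keeps \emph{individual prices} close to the market prices, and holds a \emph{subset} of a bundle that she demands at her individual prices. Everything specific to her preferences is confined to one subroutine. Their analysis assumes weak gross substitutes demands, so that no agent ever wants to return a good she holds.

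\subsection{Our contributions}

We carry the scheme of~\cite{GHV} over to the Santa Claus problem and obtain a constant factor. We call an instance \emph{restricted} if $v_i(\{j\})\in\{0,p_j\}$ for all $i$ and $j$. This constrains only the values of single goods, so it is more general than the model of~\cite{BGR}. In the two theorems below, the valuations are integer-valued and bounded by $V\ge 2$.

\begin{theorem}\label{thm:main}
There is a deterministic $14$-approximation algorithm for restricted instances of the Santa Claus problem with monotone submodular valuations. It uses $O(n^2m\log V)$ value queries and arithmetic operations. The same factor is achieved in polynomial time for XOS valuations, given value, demand, and XOS queries. For both classes, the configuration LP of a restricted instance has integrality gap at most $14$.
\end{theorem}

For additive valuations, the factor $4+\epsilon$ of~\cite{CM,DRZ} remains better, and the auction offers only a short algorithm and proof. We do not know the best possible factor for submodular valuations.

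\paragraph{Auctions with complements}
Our agents do not have gross substitutes demands. An agent who needs a fixed amount of value can use either one large good or many small ones. If she loses some of the small goods, the others become useless and she gives them up. This leaves unsold goods with positive prices, which invalidates the usual analysis of an auction.

We allow this to happen and bound the damage. An agent bids for two to three times the value she needs, and she keeps what remains of the bundle for as long as it satisfies her. Her individual prices are proportional to the contributions of the goods to that bundle, and she posts market prices between two and four times as high. To dislodge her, the others must therefore take goods carrying at least half of the total price she posted, and at least double their prices. Lemma~\ref{lem:account} shows that the total price of all small goods, sold or not, is then controlled by the bids that are still active. If the auction runs for too long, its prices form a dual certificate that the target value is unattainable.

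\paragraph{Valuation classes}
The auction accesses the valuations of small goods through a subroutine \FB{}. One greedy pass implements it for submodular valuations, and one demand query together with one XOS query implements it for XOS valuations. The XOS case answers a question from~\cite{BGR}: every regular bipartite hypergraph has an $O(1)$-relaxed perfect matching, whatever the sizes of its edges (Corollary~\ref{cor:hyper}).

\paragraph{Costs and budgets}
Rohwedder, Rouhani, and Wennmann~\cite{RRW} introduced the \emph{budgeted} Santa Claus problem. Giving good $j$ to agent $i$ costs $c_{ij}$, and the total cost may not exceed a budget $B$. They obtained a logarithmic approximation factor for additive valuations. In an auction, costs can be added to the prices, and this leads to a constant factor.

\begin{theorem}\label{thm:budget}
For every $\epsilon\in(0,1]$, there is a deterministic $(14+\epsilon)$-approximation algorithm for restricted instances of the budgeted Santa Claus problem with nonnegative integer costs and budget. It applies to both valuation classes of Theorem~\ref{thm:main}, with the same kinds of queries. It never exceeds the budget, and its running time is polynomial in the input size and $1/\epsilon$.
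\end{theorem}

\subsection{Further related work}

\paragraph{Other variants of the problem}
Without the restriction on single goods, the configuration LP has a polynomial integrality gap already for additive valuations~\cite{BS}. For such instances, $(n+m)^\epsilon$-approximations are known for additive~\cite{CCK} and for submodular valuations~\cite{BMR}. If all agents have the same submodular valuation, a constant factor was given by Krause, Rajagopal, Gupta, and Guestrin~\cite{KRGG}. A recent preprint of Chen, Feng, Hu, Li, and Zhang~\cite{CFHLZ} studies the Santa Claus problem and weighted Nash social welfare under subadditive valuations; we have not compared its statements with ours in detail.

\paragraph{Origins of the ingredients}
The division into large and small goods goes back to~\cite{BS}. On the large goods, our first algorithm is the assignment auction of~\cite{Bertsekas,DGS}, and our second uses the gross substitutes property of matchings in the manner of Kelso and Crawford~\cite{KC}. Pricing a bundle by a supporting additive function is standard in welfare maximization~\cite{DNS,FKL}, as are multiplicative price increases~\cite{KV}. Charging displaced items to the more valuable items that displaced them is familiar from streaming algorithms~\cite{FKMSZ,CK}. Monotone labels are bounded through LP duality in~\cite{GKS,KLS}. Our contribution is a bidding rule and an accounting argument that combine these ingredients into a guarantee for every agent.

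\paragraph{Organization}
Section~\ref{sec:model} sets up the model. Section~\ref{sec:auction} describes and analyzes the auction, and Section~\ref{sec:sub} implements its subroutine. Section~\ref{sec:approx} derives Theorem~\ref{thm:main} and the result on hypergraphs. Section~\ref{sec:budget} adapts the auction to budgets and proves Theorem~\ref{thm:budget}.

\section{The allocation problem and valuation classes}\label{sec:model}

Let $A=\{1,\dots,n\}$ and $G=\{1,\dots,m\}$. For a vector $y$ and a set $X$ of its indices, we write $y(X)=\sum_{j\in X}y_j$. All valuations are monotone and satisfy $v_i(\emptyset)=0$. We abbreviate $v_i(j)=v_i(\{j\})$ and $v_i(j\mid X)=v_i(X\cup\{j\})-v_i(X)$. An \emph{allocation} consists of disjoint sets $X_1,\dots,X_n\subseteq G$, which need not cover $G$. Its \emph{value} is $\min_i v_i(X_i)$, and $\OPT$ denotes the largest value of an allocation.

\subsection{Submodular and XOS valuations}

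A valuation $v$ is \emph{submodular} if $v(j\mid X)\ge v(j\mid Y)$ whenever $X\subseteq Y$ and $j\notin Y$. It is \emph{XOS} if $v(X)=\max_{a\in\mathcal A}a(X)$ for a finite set $\mathcal A\subseteq\R_+^G$ of \emph{clauses}. Valuations of both kinds are subadditive, and we assume from now on that each $v_i$ is of one of these kinds.

A \emph{value query} returns $v(X)$ for a given set $X$. A \emph{demand query} returns a set maximizing $v(X)-z(X)$ for given prices $z\in\R_+^G$. An \emph{XOS query} returns a clause $a$ with $a(X)=v(X)$ for a given set $X$.

\subsection{Large and small goods}

The auction needs only the following consequence of an instance being restricted.

\begin{definition}
Let $\tau>0$. An instance is \emph{$\tau$-separated} if $G$ is partitioned into a set $L$ of \emph{large} goods and a set $R$ of \emph{small} goods such that, for every agent $i$,
\begin{enumerate}[label=(\roman*)]
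\item $v_i(j)=0$ or $v_i(j)\ge\tau$ for all $j\in L$, and
\item $v_i(j)\le\tau$ for all $j\in R$.
\end{enumerate}
We let $L_i=\{j\in L: v_i(j)>0\}$.
\end{definition}

A restricted instance is $\tau$-separated for every $\tau$, with $L=\{j:p_j>\tau\}$. In any separated instance, monotonicity and subadditivity give
\begin{equation}\label{eq:nolarge}
v_i(C)=v_i(C\cap R)\qquad\text{whenever } C\cap L_i=\emptyset .
\end{equation}

\subsection{The configuration LP}

For $T>0$, let $\mathcal C_i(T)=\{C\subseteq G: v_i(C)\ge T\}$. The \emph{configuration LP}, denoted by $\CLP(T)$, asks for numbers $x_{i,C}\ge0$, where $i\in A$ and $C\in\mathcal C_i(T)$, such that
\[
\sum_{C}x_{i,C}=1\quad\text{for all } i\in A,
\qquad\qquad
\sum_{i}\sum_{C\ni j}x_{i,C}\le1\quad\text{for all } j\in G .
\]
It is feasible whenever $T\le\OPT$. It enters only the analysis, through weak duality.

\begin{lemma}\label{lem:dual}
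Let $y\in\R_+^G$ and $u\in\R^A$ satisfy $y(C)\ge u_i$ for all $i\in A$ and $C\in\mathcal C_i(T)$. If $\CLP(T)$ is feasible, then $u(A)\le y(G)$.
\end{lemma}
\begin{proof}
For a feasible $x$, we have $u(A)=\sum_{i,C}x_{i,C}\,u_i\le\sum_{i,C}x_{i,C}\,y(C)\le y(G)$.
\end{proof}

\section{The auction algorithm}\label{sec:auction}

In this section the instance is $1$-separated; other values of $\tau$ reduce to this case by scaling. Algorithm~\ref{alg:main} either finds an allocation of value at least $1$ or proves that $\CLP(14)$ is infeasible. Large goods are bought one at a time, and small goods are bought through bids of the following form.

\begin{definition}[Bid]\label{def:bid}
A \emph{bid} of agent $i$ is a triple $(S,q,\pi)$, consisting of a set $S\subseteq R$, \emph{weights} $q_j>0$ for $j\in S$, and a \emph{rate} $\pi>0$, such that
\[
2\le q(S)\le 3\qquad\text{and}\qquad v_i(X)\ge q(X)\ \text{ for all }X\subseteq S .
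\]
The \emph{individual price} of a good $j\in S$ is $\pi q_j$. Its \emph{posted price} is $\lambda q_j$, where
\[
\lambda=\frac{4\pi}{q(S)-1}\in[2\pi,4\pi].
\]
\end{definition}

The algorithm maintains the following objects and invariants.
\begin{enumerate}[label=(\alph*)]
\item\label{inv:price} There are \emph{market prices} $y\in\R_+^G$. They start at $0$ and never decrease. The prices of large goods are integers.
\item\label{inv:level} Each agent $i$ has an integer \emph{level} $u_i\ge0$, and $y(C)\ge u_i$ for all $C\in\mathcal C_i(14)$.
\item\label{inv:part} The agents hold disjoint sets $X_i$ and are partitioned into $W$, $A_L$, and $A_R$. The \emph{waiting} agents in $W$ hold nothing. Each $i\in A_L$ holds a single good from $L_i$.
\item\label{inv:large} Every large good $j$ with $y_j>0$ is held by some $i\in A_L$, and $y_j=u_i+1$.
\item\label{inv:small} Each $i\in A_R$ has an \emph{active} bid $(S,q,\pi)$ with $12\pi=u_i+1$. She holds a set $X_i\subseteq S$ with $q(X_i)\ge1$. The market price of every good in $X_i$ equals its posted price in this bid.
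\item\label{inv:total} $y(R)\le\sum_{i\in A_R}(u_i+1)$.
\end{enumerate}
A small good may have a positive price without being held. Invariant~\ref{inv:total} limits how much of the total price such goods can carry. The invariants justify both ways in which the algorithm can stop.

\begin{lemma}\label{lem:term}
Suppose that \ref{inv:price}--\ref{inv:total} hold. If $W=\emptyset$, then $(X_i)_{i\in A}$ is an allocation of value at least $1$. If some waiting agent has level at least $n$, then $\CLP(14)$ is infeasible.
\end{lemma}
\begin{proof}
An agent in $A_L$ has value at least $1$ by separation. An agent in $A_R$ has $v_i(X_i)\ge q(X_i)\ge1$. This proves the first statement.

By \ref{inv:large} and \ref{inv:total},
\begin{equation}\label{eq:total}
y(G)\le\sum_{i\notin W}(u_i+1).
\end{equation}
If a waiting agent has level at least $n$, then $y(G)\le u(A\setminus W)+n-1<u(A)$. The second statement now follows from \ref{inv:level} and Lemma~\ref{lem:dual}.
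\end{proof}

Bids are produced by the following subroutine, which is implemented in Section~\ref{sec:sub}.

\begin{center}\fbox{\begin{minipage}{0.9\textwidth}
\textsf{Subroutine} $\FB(i,z,\pi)$

\smallskip
\textbf{Input:} An agent $i$, prices $z_j\ge0$ for $j\in R$, and a rate $\pi>0$.

\textbf{Output:} One of the following.
\begin{enumerate}[label=(\Alph*),nosep]
\item\label{out:bid} A bid $(S,q,\pi)$ of agent $i$ with $z_j\le\pi q_j$ for all $j\in S$.
\item\label{out:none} The answer ``none'', allowed only if $z(C)\ge\pi\,(v_i(C)-2)$ for all $C\subseteq R$.
\end{enumerate}
\end{minipage}}\end{center}

In each \emph{step}, a waiting agent tries to buy at her current level, first a large good and then a bundle of small goods. If both attempts fail, she has evidence that all of her configurations are expensive, and her level goes up.

\begin{theorem}\label{thm:auction}
On a $1$-separated instance, Algorithm~\ref{alg:main} stops after at most $5n^2$ steps. It returns an allocation of value at least $1$ or correctly reports that $\CLP(14)$ is infeasible. Each step makes at most one call to \FB{} and takes $O(m)$ further operations.
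\end{theorem}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Auction algorithm}\label{alg:main}
\KwIn{A $1$-separated instance.}
\KwOut{An allocation of value at least $1$, or the report that $\CLP(14)$ is infeasible.}
$y\gets0$; $u\gets0$; all agents are waiting\;
\While{there is a waiting agent $i$}{
  \uIf(\tcp*[f]{Case 1}){some $j\in L_i$ has $y_j\le u_i$}{
    the holder of $j$, if there is one, loses $j$ and becomes waiting\;
    $X_i\gets\{j\}$; $y_j\gets u_i+1$; move $i$ to $A_L$\;}
  \uElseIf(\tcp*[f]{Case 2}){$\FB(i,y,(u_i+1)/12)$ returns a bid $(S,q,\pi)$}{
    $\OB(i,S,q,\pi)$\;}
  \Else(\tcp*[f]{Case 3}){
    $u_i\gets u_i+1$\;
    \lIf{$u_i=n$}{\Return ``infeasible''}}
}
\Return $(X_i)_{i\in A}$\;
\end{algorithm}

\subsection{Description of the algorithm}

\paragraph{The Outbid subroutine}
A call $\OB(i,S,q,\pi)$ does the following.
\begin{enumerate}
\item Every good $j\in S$ is taken from its holder, if it has one, and $y_j$ is set to the posted price $\lambda q_j$.
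\item Agent $i$ receives $X_i=S$ and moves to $A_R$. The bid $(S,q,\pi)$ becomes her active bid.
\item Every other agent $h\in A_R$ whose remaining goods have weight less than $1$ in her own active bid \emph{drops} that bid. She releases these goods and becomes waiting. The released goods keep their prices.
\end{enumerate}

\paragraph{Steps}
Only waiting agents take steps, and they may be chosen in any order. Hence the level of an agent does not change while she holds goods. An agent in $A_R$ does not replace the goods she loses. She stays with what is left until its weight falls below $1$, and then starts afresh. At that point she may buy a large good instead of a new bundle.

\subsection{Analysis}

Invariants \ref{inv:price}--\ref{inv:small} follow directly from the rules of the auction. The main work is Lemma~\ref{lem:account}, which gives \ref{inv:total}. The number of steps is then bounded by observing that each step raises either a level or the total price.

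\begin{lemma}\label{lem:inv}
Invariants \ref{inv:price}--\ref{inv:small} hold after every step.
\end{lemma}
\begin{proof}
They hold initially. In Case 1, the price of $j$ rises from at most $u_i$ to the integer $u_i+1$. In Case 2, the price of each $j\in S$ rises from at most $\pi q_j$ to at least $2\pi q_j$. This gives \ref{inv:price}.

Since prices never decrease, \ref{inv:level} needs to be checked only in Case 3. Let $u_i$ be the level before the increase, and let $C\in\mathcal C_i(14)$. Suppose first that $C$ contains a good $j\in L_i$. Then $y_j>u_i$ because Case 1 did not apply, and so $y(C)\ge u_i+1$ by integrality. Otherwise $v_i(C\cap R)\ge14$ by \eqref{eq:nolarge}, and \ref{out:none} gives
\[
y(C)\ge\frac{u_i+1}{12}\,(14-2)=u_i+1 .
\]

Invariant \ref{inv:part} is clear. The price of a good changes only when it is given to a new holder, and the levels of holders do not change. A large good leaves its holder only by passing to another agent. These facts give \ref{inv:large}, and together with the third part of \OB{} they give \ref{inv:small}.
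\end{proof}

We state the next lemma for arbitrary sequences of bids, so that it can be reused in Section~\ref{sec:budget}.

\begin{lemma}\label{lem:account}
Consider a sequence of calls to \OB{} by waiting agents, starting with all small goods unheld and priced at $0$. Suppose that the prices and holders of small goods change only through these calls. Let $(S_k,q^k,\pi_k)$ be the bid in the $k$th call, let $o_k$ be the value of $y(S_k)$ just before that call, and put $\sigma_k=\pi_k\,q^k(S_k)-o_k$. Then, after every call,
\[
y(R)+2\sum_k\sigma_k\ \le\ 12\sum_{k\text{ active}}\pi_k .
\]
\end{lemma}
\begin{proof}
Write $Q_k=q^k(S_k)\in[2,3]$ and $\lambda_k=4\pi_k/(Q_k-1)$. The $k$th call changes the total price of $S_k$ from $o_k$ to $\lambda_kQ_k$. Therefore
\begin{equation}\label{eq:tele}
y(R)=\sum_k(\lambda_kQ_k-o_k)=\sum_k(\lambda_kQ_k+2o_k)-3\sum_k o_k .
\end{equation}
We bound the two sums on the right separately.

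For $Q\in[2,3]$, we have
\[
12-\frac{4Q}{Q-1}-2Q=\frac{2(Q-2)(3-Q)}{Q-1}\ge0 .
\]
Substituting $o_k=\pi_kQ_k-\sigma_k$, we obtain
\begin{equation}\label{eq:pay}
\lambda_kQ_k+2o_k=\pi_k\Bigl(\frac{4Q_k}{Q_k-1}+2Q_k\Bigr)-2\sigma_k\le12\pi_k-2\sigma_k .
\end{equation}

Now let $k$ be a bid that has been dropped. Let $D_k\subseteq S_k$ be the set of goods that later calls took from its owner while the bid was active. The goods that remained had weight less than $1$, so $q^k(D_k)>Q_k-1$. Each $j\in D_k$ still had price $\lambda_kq^k_j$ when it was taken by a later call $k'$, and this price is one of the terms of $o_{k'}$. Before call $k'$, good $j$ had only one holder, so no term is assigned to two different bids $k$. It follows that
\begin{equation}\label{eq:refund}
\sum_{k'} o_{k'}\ \ge\sum_{k\text{ dropped}}\lambda_k\,q^k(D_k)\ \ge\sum_{k\text{ dropped}}\lambda_k(Q_k-1)\ =\ 4\sum_{k\text{ dropped}}\pi_k .
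\end{equation}
Inserting \eqref{eq:pay} and \eqref{eq:refund} into \eqref{eq:tele} gives
\[
y(R)\le12\sum_k\pi_k-2\sum_k\sigma_k-12\sum_{k\text{ dropped}}\pi_k .
\]
Every bid is either active or dropped, so this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
Condition \ref{out:bid} ensures $\sigma_k\ge0$ for every call to \OB. The active bids are those of the agents $i\in A_R$, and they satisfy $12\pi=u_i+1$. Thus Lemma~\ref{lem:account} gives \ref{inv:total}. By Lemmas~\ref{lem:inv} and~\ref{lem:term}, the output is correct.

No level exceeds $n$, so Case 3 occurs at most $n^2$ times. An agent who is not waiting has level at most $n-1$, so \eqref{eq:total} gives $y(G)\le n^2$ throughout. A step in Case 1 raises $y(G)$ by at least $1$. A step in Case 2, with $Q=q(S)\in[2,3]$, raises it by at least
\[
(\lambda-\pi)\,Q=\pi\,\frac{Q(5-Q)}{Q-1}\ge3\pi\ge\frac14 .
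\]
Here we used $Q(5-Q)\ge6$, $Q-1\le2$, and $\pi\ge1/12$. Hence Cases 1 and 2 occur at most $4n^2$ times in total.

If we store the holder of each good and the remaining weight of each active bid, then a step takes $O(m)$ operations apart from \FB.
\end{proof}

\section{Implementing the bundle subroutine}\label{sec:sub}

Fix an agent of a $1$-separated instance and write $v$ for her valuation. Recall that $v(j)\le1$ for all $j\in R$. We must find either a bid satisfying \ref{out:bid} or establish the inequalities in \ref{out:none}.

\subsection{Submodular valuations}

\begin{lemma}\label{lem:submod}
For a monotone submodular valuation, \FB{} can be implemented with $O(m)$ value queries and operations.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$ and scan the small goods once, in any order. If the current good $j$ satisfies $v(j\mid S)>0$ and $z_j\le\pi\,v(j\mid S)$, set $q_j=v(j\mid S)$ and add $j$ to $S$. As soon as $v(S)\ge2$, return $(S,q,\pi)$. If the scan ends with $v(S)<2$, return ``none''.

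Suppose that we return $(S,q,\pi)$. We have $q(S)=v(S)\ge 2$. The last good added at most $1$ to a value below $2$, so $q(S)\le3$. For $j\in S$, let $S_{<j}$ be the set of goods added before $j$. For every $X\subseteq S$, submodularity gives
\[
v(X)=\sum_{j\in X}v(j\mid X\cap S_{<j})\ge\sum_{j\in X}v(j\mid S_{<j})=q(X).
\]
Thus $(S,q,\pi)$ is a bid, and it satisfies \ref{out:bid} by construction.

Suppose that we return ``none'', and let $S$ be the final set. Each $j\in R\setminus S$ had marginal value at most $z_j/\pi$ when it was scanned. By submodularity, $v(j\mid S)\le z_j/\pi$. Hence, for every $C\subseteq R$,
\[
v(C)\le v(S)+\sum_{j\in C\setminus S}v(j\mid S)\le2+z(C)/\pi ,
\]
which is \ref{out:none}.
\end{proof}

\subsection{XOS valuations}

\begin{lemma}\label{lem:xos}
For an XOS valuation, \FB{} can be implemented with one demand query, one XOS query, and $O(m)$ operations.
\end{lemma}
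\begin{proof}
Make a demand query in which each small good $j$ has price $z_j/\pi$ and each large good has a price exceeding $v(G)$. The answer is a set $D\subseteq R$ that maximizes $v(D)-z(D)/\pi$ among the subsets of $R$. Let $a$ be a clause with $a(D)=v(D)$.

If $a(D)<2$, then every $C\subseteq R$ satisfies $v(C)-z(C)/\pi\le v(D)<2$, and we return ``none''.

Otherwise, note that for each $j\in D$ the optimality of $D$ gives
\[
z_j/\pi\le v(D)-v(D\setminus\{j\})\le a(D)-a(D\setminus\{j\})=a_j .
\]
Collect goods $j\in D$ with $a_j>0$ into a set $S$ until $a(S)\ge2$, and put $q_j=a_j$. Since $a_j\le v(j)\le1$, we have $q(S)\le3$. Since $a$ is a clause, $v(X)\ge q(X)$ for all $X\subseteq S$. So $(S,q,\pi)$ is a bid satisfying \ref{out:bid}.
\end{proof}

\section{Approximating the max-min value}\label{sec:approx}

It remains to search for the right target value.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
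We first query the $nm$ values of single goods. For a target $T>0$, multiply all valuations by $14/T$. The resulting instance is restricted, and hence $1$-separated. By Theorem~\ref{thm:auction}, the auction either finds an allocation whose original value is at least $T/14$, or shows that $\CLP(T)$ is infeasible for the original instance. This proves the bound on the integrality gap.

Now perform a binary search on the integers. We maintain $T_0<T_1$ such that $\OPT<T_1$, together with an allocation of value at least $T_0/14$. Initially $T_0=0$ and $T_1=V+1$. We run the auction with an integer target $T$ halfway between them. If it finds an allocation, we set $T_0=T$. Otherwise $\OPT<T$, and we set $T_1=T$. After $O(\log V)$ runs we have $T_1=T_0+1$, and so $T_0\ge\OPT$.

The bounds on the running time follow from Theorem~\ref{thm:auction} and Lemmas~\ref{lem:submod} and~\ref{lem:xos}. Each new price is computed from a level and the answers to queries, without arithmetic on earlier prices. Thus all numbers have polynomial encoding length.
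\end{proof}

The algorithm of~\cite{BGR} reduces the problem to finding a relaxed perfect matching in a regular, non-uniform bipartite hypergraph. That paper obtains a doubly logarithmic relaxation factor and asks whether a constant suffices. The auction gives a positive answer.

\begin{corollary}\label{cor:hyper}
Suppose that each agent $i$ has a list $\mathcal E_i$ of $\ell\ge1$ subsets of $G$, of arbitrary sizes, and that every good lies in at most $\ell$ members of these lists altogether. Then one can find in polynomial time sets $C_i\in\mathcal E_i$ and pairwise disjoint subsets $S_i\subseteq C_i$ with $|S_i|\ge\lfloor|C_i|/14\rfloor$ for all $i$.
\end{corollary}
\begin{proof}
An agent whose list contains a set of fewer than $14$ goods takes that set with $S_i=\emptyset$, and we remove her. Give each remaining agent the XOS valuation
\[
v_i(X)=\max_{C\in\mathcal E_i}\frac{14\,|X\cap C|}{|C|}.
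\]
Its clauses are listed explicitly, so all three kinds of queries can be answered in polynomial time. Every single good has value at most $1$, so the instance is $1$-separated with $L=\emptyset$. Putting weight $1/\ell$ on each member of each list gives a feasible solution to $\CLP(14)$. By Theorem~\ref{thm:auction} and Lemma~\ref{lem:xos}, the auction finds disjoint sets $X_i$ with $v_i(X_i)\ge1$. Choose $C_i\in\mathcal E_i$ attaining the maximum in $v_i(X_i)$, and let $S_i=X_i\cap C_i$.
\end{proof}

\section{The auction algorithm for budgeted allocations}\label{sec:budget}

We are now also given integer costs $c_{ij}\ge0$ and an integer budget $B\ge0$. Write $c_i(X)=\sum_{j\in X}c_{ij}$. Only allocations with $\sum_ic_i(X_i)\le B$ are allowed. Let $\CLP(T,B)$ be $\CLP(T)$ with the additional constraint $\sum_{i,C}x_{i,C}\,c_i(C)\le B$.

We again work with a $1$-separated instance. Fix a rational $\eta\in(0,1]$, and set
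\[
N=14+12\eta,\qquad \delta=\frac1{2n}.
\]
We change the auction in three ways.
\begin{itemize}
\item Agent $i$ sees the price $y_j+c_{ij}$ for a small good $j$.
\item Levels grow geometrically, so that the running time depends only logarithmically on $B$.
\item Large goods have no prices. They are assigned by a maximum-weight matching, which avoids any loss in cost on this side of the market.
\end{itemize}
Let $H$ be the bipartite graph on $A$ and $L$ that has an edge $ij$ for each $j\in L_i$. Given the levels $u$, the \emph{weight} of this edge is $u_i-c_{ij}$. The agents are partitioned into $W$, $A_L$, and $A_R$ as before, and the invariants are as follows.
\begin{enumerate}[label=(B\alph*)]
\item\label{b:level} The prices of small goods never decrease. For every agent $i$ and every $C\subseteq R$ with $v_i(C)\ge N$, we have $y(C)+c_i(C)\ge u_i$.
\item\label{b:match} The agents in $A_L$ are those covered by a maximum-weight matching $M$ of $H$. Each of them holds the good matched to her.
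\item\label{b:small} Invariant \ref{inv:small} holds, with $12\pi\le u_i+\delta$ in place of $12\pi=u_i+1$.
\end{enumerate}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Auction algorithm with a budget}\label{alg:budget}
\KwIn{A $1$-separated instance, costs $c$, a budget $B$, and $\eta\in(0,1]$.}
$y\gets0$; $u\gets0$; $M\gets\emptyset$; all agents are waiting\;
\While{there is a waiting agent $i$}{
  \lIf{$u_i>B+1/2$}{\Return ``infeasible''}
  $u^+\gets(1+\eta)u_i+\delta$;\quad $\pi\gets u^+/(12(1+\eta))$\;
  \eIf{$\FB(i,y+c_i,\pi)$ returns a bid $(S,q,\pi)$}{
    $\OB(i,S,q,\pi)$\;}{
    $u_i\gets u^+$;\quad $I\gets A_L\cup\{i\}$\;
    $M\gets$ a maximum-weight matching in the subgraph of $H$ induced by $I\cup L$\;
    $A_L\gets$ the agents covered by $M$; the other agents of $I$ are waiting\;}
}
\leIf{$\sum_ic_i(X_i)\le B$}{\Return $(X_i)_{i\in A}$}{\Return ``infeasible''}
\end{algorithm}

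\subsection{Description of the algorithm}

A waiting agent first tries to buy small goods. If she fails, her level rises, which makes her more attractive to the matching. The matching is then recomputed among its current agents and the agent who just rose. Agents in $A_R$ are left out of this computation, because Lemma~\ref{lem:account} does not permit them to give up an active bid voluntarily.

\subsection{Analysis}

\begin{theorem}\label{thm:auctionB}
Algorithm~\ref{alg:budget} stops after $O\bigl((n/\eta+m)\log(nm(B+2))\bigr)$ steps. It returns an allocation of value at least $1$ and cost at most $B$, or correctly reports that $\CLP(N,B)$ is infeasible.
\end{theorem}

We first verify the invariants. The argument for \ref{b:match} is the usual proof that matchings have the gross substitutes property.

\begin{lemma}\label{lem:invB}
Invariants \ref{b:level}--\ref{b:small} hold after every step.
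\end{lemma}
\begin{proof}
They hold initially; the empty matching is optimal for $u=0$ because the costs are nonnegative.

Suppose that a step calls \OB. Since $y_j\le y_j+c_{ij}\le\pi q_j$ for $j\in S$, the prices of these goods at least double. Moreover, $12\pi=u_i+\delta/(1+\eta)\le u_i+\delta$. No level changes, and all three invariants are preserved.

Suppose instead that the level of $i$ rises. By \ref{out:none}, every $C\subseteq R$ with $v_i(C)\ge N$ satisfies $y(C)+c_i(C)\ge\pi(N-2)=u^+$. This gives \ref{b:level}, and \ref{b:small} is unaffected. For \ref{b:match}, we must show that some maximum-weight matching of $H$ for the new levels covers only agents in $I$.

Let $w$ denote the new weights. Let $M$ be the old matching, and let $M'$ be a maximum-weight matching of $H$ for $w$. Let $P$ be the edge set of the component of $M\triangle M'$ containing $i$, which is empty if $M'$ does not cover $i$. Let $P'=(M\triangle M')\setminus P$. Neither $M$ nor the matching $M\triangle P'$ covers $i$, so their weights have not changed. The optimality of $M$ for the old levels thus gives $w(M\triangle P')\le w(M)$. Since
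\[
w(M\triangle P)+w(M\triangle P')=w(M)+w(M'),
\]
the matching $M\triangle P$ has maximum weight. If $P$ is nonempty, it is a path that starts at $i$ with an edge of $M'$. Every later agent on this path is reached along an edge of $M$. Hence $M\triangle P$ covers only agents in $I$.
\end{proof}

The next lemma bounds the cost and the levels of the waiting agents at the same time. We write $c(M)$ for the total cost of the edges of $M$.

\begin{lemma}\label{lem:cost}
If $\CLP(N,B)$ is feasible, then initially and after every step,
\[
c(M)+\sum_{i\in A_R}c_i(X_i)+u(W)\le B+\frac12 .
\]
\end{lemma}
\begin{proof}
Let $x$ be a feasible solution, and consider a pair $(i,C)$ with $C\in\mathcal C_i(N)$. If $C$ meets $L_i$, choose a good $j(i,C)\in C\cap L_i$. In this case
\[
u_i\le\bigl(u_i-c_{i,j(i,C)}\bigr)+c_i(C).
\]
If $C$ does not meet $L_i$, then \eqref{eq:nolarge} and \ref{b:level} give
\[
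u_i\le y(C\cap R)+c_i(C).
\]
Let $\xi_{ij}$ be the sum of $x_{i,C}$ over the sets $C$ with $j(i,C)=j$. The constraints of the LP show that $\xi$ is a fractional matching in $H$. The matching polytope of a bipartite graph is integral, so \ref{b:match} bounds the weight of $\xi$ by $u(A_L)-c(M)$. Summing the two displayed inequalities with coefficients $x_{i,C}$ now yields
\begin{equation}\label{eq:dualB}
u(A)\le u(A_L)-c(M)+y(R)+B .
\end{equation}

Next, apply Lemma~\ref{lem:account}. If the $k$th bid was placed by agent $i$, then \ref{out:bid} with $z=y+c_i$ gives $\sigma_k\ge c_i(S_k)\ge0$. Each agent in $A_R$ holds a subset of the set in her active bid. Together with \ref{b:small}, this gives
\begin{equation}\label{eq:accB}
y(R)+\sum_{i\in A_R}c_i(X_i)\le u(A_R)+n\delta .
\end{equation}
Adding \eqref{eq:dualB} and \eqref{eq:accB}, and using $n\delta=1/2$, proves the lemma.
\end{proof}

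\begin{proof}[Proof of Theorem~\ref{thm:auctionB}]
A returned allocation has value at least $1$ by \ref{b:match} and \ref{b:small}, and its cost is checked explicitly. Suppose that $\CLP(N,B)$ is feasible. By Lemma~\ref{lem:cost}, no waiting agent ever has a level above $B+1/2$. When no agent is waiting, the total cost is an integer that is at most $B+1/2$, and hence at most $B$. So the algorithm does not report infeasibility.

We now count the steps, without assuming feasibility. After $t\ge1$ increases, a level is at least $\delta(1+\eta)^{t-1}$. A level is increased only while it is at most $B+1/2$. Thus there are $O(n\eta^{-1}\log(n(B+2)))$ increases in total.

Every bid has a rate between $\delta/24$ and $(B+1)/12$. Posted prices are at most $4\pi q(S)\le12\pi$, so no price exceeds $B+1$. In each call to \OB{}, mark a good $j\in S$ with $q_j\ge2/m$; one exists because $q(S)\ge2$. The new price of the marked good is at least twice its old price, and it is at least $2\pi q_j\ge1/(12nm)$. Each good is therefore marked at most $1+\log_2(12nm(B+1))$ times. This bounds the number of calls by $O(m\log(nm(B+2)))$.
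\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:budget}]
Take $\eta=1/\lceil12/\epsilon\rceil$, so that $N\le14+\epsilon$. For a target $T>0$, multiply the valuations by $N/T$ and run Algorithm~\ref{alg:budget}. It either returns an allocation within the budget whose original value is at least $T/N$, or shows that no allocation within the budget has value at least $T$. We conclude by the binary search from the proof of Theorem~\ref{thm:main}, starting from the empty allocation.

Each step makes at most one call to \FB{} and solves at most one maximum-weight bipartite matching problem. Each level is updated $O(\eta^{-1}\log(n(B+2)))$ times, so the levels and prices have encoding length polynomial in the input size and $1/\epsilon$.
\end{proof}

\end{document}
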